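\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amsthm,enumerate}

\let\epsilon=\varepsilon
\let\phi=\varphi
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Isometries of Hilbert's and Thompson's metric spaces in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the surjective isometries of Hilbert's metric on the interior of the cone of an arbitrary order unit space: each one is induced by a linear isomorphism or by a gauge-reversing bijection. Together with a theorem of Roelands and Tiersma this shows, for complete spaces, that Hilbert's metric determines the cone, and that isometries other than collineations exist precisely for JB-algebras of rank at least three. This answers de la Harpe's question in all dimensions. The key step is to recover, from the metric alone, how Busemann functions split into Funk and reverse-Funk parts. We also obtain the corresponding classification for Thompson's metric and a dimension-free stability theorem.
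\end{abstract}

\section{Introduction}
By the Mazur-Ulam theorem \cite{MU}, every surjective isometry between real normed spaces is affine, so the metric of a normed space determines its linear structure. This paper deals with the same problem for Hilbert's metric spaces \cite{Hil}. Let $\Sigma$ be a convex set that meets every line through two of its points in a bounded open segment. Hilbert's distance between two points of $\Sigma$ is the logarithm of the cross-ratio that they form with the end-points of this segment. Projective transformations of $\Sigma$, or \emph{collineations}, are therefore isometries. De la Harpe \cite{dlH} showed that strictly convex domains in $\R^n$ have no other isometries, whereas the triangle does, and he asked for which domains this happens.

The problem is best expressed in terms of cones. One can identify $\Sigma$ with the set $\PP(C^\circ)$ of rays in the interior of the cone $C$ of an order unit space $V$. Writing $M(x/y):=\inf\{\lambda\colon \lambda y-x\in C\}$, \emph{Hilbert's metric} on $\PP(C^\circ)$ and \emph{Thompson's metric} \cite{Tho} on $C^\circ$ are given by
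\[
\delta_C(x,y):=\log \big(M(x/y)M(y/x)\big),\qquad d_C(x,y):=\log\max\{M(x/y),M(y/x)\}.
\]
Let $K$ be the cone of a second order unit space $W$. A bijection $T\colon C^\circ\to K^\circ$ is \emph{gauge-preserving} if $M(Tx/Ty)=M(x/y)$ for all $x,y$, and \emph{gauge-reversing} if $M(Tx/Ty)=M(y/x)$ for all $x,y$. Maps of either kind preserve both metrics. Gauge-preserving bijections are linear \cite{NS,Sch}. The basic gauge-reversing bijection is matrix inversion on the positive definite matrices.

In finite dimensions de la Harpe's question was answered for polytopes by Lemmens and Walsh \cite{LW}, for planar domains by Matveev and Troyanov \cite{MT}, and in general by Walsh \cite{Wa2}. Walsh proved that every isometry comes from a gauge-preserving or a gauge-reversing map, and that maps of the second kind exist only for symmetric cones. In infinite dimensions the isometries have been found for particular classes of cones: positive operators on a Hilbert space \cite{Mol}, strictly convex domains and spaces of continuous functions \cite{LRW1}, JBW-algebras \cite{LRW2}, and JB-algebras \cite{RW}. Walsh \cite{Wa3} described the Busemann points of general cones, and used them to decide which Hilbert's metric spaces are isometric to Banach spaces. Roelands and Tiersma \cite{RT} showed that the complete order unit spaces with a gauge-reversing map are the JB-algebras. To our knowledge, the question behind these works has remained open.

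\begin{question}\label{q}
Is every surjective isometry between Hilbert's metric spaces, of any dimension, induced by a gauge-preserving or a gauge-reversing map?
\end{question}

The question also arises in dynamics. Lemmens, Lins, Nussbaum and Wortel \cite{LLNW} write horofunctions of $\delta_C$ as sums of a Funk and a reverse-Funk horofunction, and obtain Wolff and Denjoy-Wolff type theorems by following the two summands separately. Their method needs a map that is induced by an order-preserving homogeneous map of the cone. It is not evident that the splitting has any meaning for the metric space itself, and on symmetric cones inversion interchanges the summands; compare \cite[Section 5.1]{LLNW}.

We answer Question \ref{q} affirmatively, without assuming completeness, separability, or anything about the boundary of the cone. By a \emph{lift} of a map $\Phi\colon\PP(C^\circ)\to\PP(K^\circ)$ we mean a map $C^\circ\to K^\circ$ that induces $\Phi$ on rays.

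\begin{theorem}\label{thm:H}
Let $V$ and $W$ be order unit spaces with cones $C$ and $K$. Every surjective isometry $\Phi\colon(\PP(C^\circ),\delta_C)\to(\PP(K^\circ),\delta_K)$ has a lift which is either
\begin{enumerate}[(a)]
\item the restriction of a linear isomorphism $V\to W$ mapping $C$ onto $K$, or
\item a gauge-reversing bijection of $C^\circ$ onto $K^\circ$.
\end{enumerate}
\end{theorem}

In particular, the square of any surjective isometry of $\PP(C^\circ)$ has a linear lift, so it belongs to the class of maps studied in \cite{LLNW}. Theorem \ref{thm:H} and \cite{RT} together settle de la Harpe's question. We say that a JB-algebra has \emph{rank at least three} if some element has three or more spectral values.

\begin{corollary}\label{cor:JB}
Let $V$ and $W$ be complete order unit spaces with cones $C$ and $K$.
\begin{enumerate}[(i)]
\item The spaces $(\PP(C^\circ),\delta_C)$ and $(\PP(K^\circ),\delta_K)$ are isometric if and only if $C$ and $K$ are linearly isomorphic.
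\item The space $\PP(C^\circ)$ has a surjective isometry that is not a collineation if and only if $C$ is the cone of squares of a unital JB-algebra of rank at least three. In that case the collineations have index two in the isometry group, and inversion represents the other coset.
\end{enumerate}
\end{corollary}

As Theorem \ref{thm:H} holds in all dimensions, it also yields a stability result that is uniform over all convex domains; see Corollary \ref{cor:stable}. For Thompson's metric the two kinds of map can occur side by side.

\begin{theorem}\label{thm:T}
Let $\Phi\colon(C^\circ,d_C)\to(K^\circ,d_K)$ be a surjective isometry. There are direct sum decompositions $C=C_1\oplus C_2$ and $K=K_1\oplus K_2$, in which a summand may be zero, such that
\[
\Phi(x_1+x_2)=\Phi_1(x_1)+\Phi_2(x_2)\qquad\text{for all }x_1\in C_1^\circ,\ x_2\in C_2^\circ,
\]
where $\Phi_1\colon C_1^\circ\to K_1^\circ$ is a linear bijection and $\Phi_2\colon C_2^\circ\to K_2^\circ$ is a gauge-reversing bijection.
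\end{theorem}

Theorem \ref{thm:T} was proved in finite dimensions in \cite{Wa2} and for JB-algebras in \cite{LRW2}. It is much easier than Theorem \ref{thm:H}, and our proof in Section \ref{sec:T} adapts Walsh's argument.

The idea of letting an isometry act on Busemann points, and asking whether it interchanges their Funk and reverse-Funk parts, is also due to Walsh \cite{Wa2}. His proof for Hilbert's metric uses extreme points of the domain, of which there may be none in infinite dimensions; the unit ball of $c_0$ is an example. We proceed differently. In Section \ref{sec:graph} we regard the Busemann functions as the edges of a bipartite graph, and use Lipschitz constants to detect when two edges meet. An isometry then preserves or interchanges the two sides of each connected component. In Section \ref{sec:H} we show that a nontrivial component whose sides are interchanged accounts for the whole boundary, which gives (b). If there is no such component, the isometry is linear on certain subcones that cover all straight lines, which gives (a). The proofs of Theorems \ref{thm:H} and \ref{thm:T} use only basic functional analysis.

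\section{Preliminaries}\label{sec:pre}
An \emph{order unit space} $(V,C,u)$ is a real vector space $V$ with a convex cone $C$ and a point $u\in C$ satisfying the following conditions, where $v\leq w$ means $w-v\in C$. We have $C\cap(-C)=\{0\}$, each $v\in V$ is dominated by a multiple of $u$, and $v\leq\epsilon u$ for all $\epsilon>0$ implies $v\leq 0$. We use the norm $\|v\|:=\inf\{\lambda\geq0\colon -\lambda u\leq v\leq\lambda u\}$, and call $V$ \emph{complete} if this norm is complete. The cone $C$ is closed, and any point of $C^\circ$ can serve as $u$. Every closed cone with nonempty interior in a Banach space gives an order unit space.

The function $M(v/x)$ is defined and continuous for $v\in V$ and $x\in C^\circ$. We write $[x]$ for the ray through $x$, and identify functions on $\PP(C^\circ)$ with scale-invariant functions on $C^\circ$. Throughout, $(W,K,u')$ is a second order unit space.

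A nonzero positive linear functional is called \emph{pure} if it spans an extreme ray of the dual cone $C^*$.

\begin{lemma}\label{lem:pure}
For $v\in V$ and $x\in C^\circ$ we have $M(v/x)=\max\{\phi(v)/\phi(x)\colon\phi\text{ pure}\}$. Consequently, $v\in C$ if and only if $\phi(v)\geq0$ for all pure $\phi$, and a point of $C$ lies in $\partial C$ if and only if some pure functional vanishes on it.
\end{lemma}
\begin{proof}
The linear functionals dominated by the sublinear function $M(\cdot/x)$ are those $\phi\in C^*$ with $\phi(x)=1$. They form a weak* compact convex set whose extreme points are pure. Now apply the Hahn-Banach and Krein-Milman theorems.
\end{proof}

The following property will replace compactness. It is automatic in finite dimensions.

\begin{definition}
The space $V$ is \emph{saturated} if for each decreasing sequence $(x_n)_n$ in $C$ and all $w_1,w_2\in C^\circ$ there exists $c\in C$ such that $c\leq x_n$ for all $n$, and $M(c/w_i)=\lim_n M(x_n/w_i)$ for $i=1,2$.
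\end{definition}

Let $(V_k,C_k,u_k)$, $k\geq1$, be order unit spaces and let $\U$ be a free ultrafilter on $\mathbb N$. The \emph{ultraproduct} $V_\U$ is the space of bounded sequences $(v_k)_k$, with $v_k\in V_k$, modulo those with $\lim_\U\|v_k\|=0$. Let $C_\U$ consist of the classes having a representative with $v_k\in C_k$ for all $k$. Equivalently, $\lim_\U M(-v_k/u_k)\leq0$. It follows that $(V_\U,C_\U,(u_k)_k)$ is an order unit space. Its interior points are the classes of bounded sequences $(x_k)_k$ with $x_k\geq\epsilon u_k$ for some $\epsilon>0$ and all $k$, and
\begin{equation}\label{eq:ultra}
M\big((v_k)_k/(x_k)_k\big)=\lim_\U M(v_k/x_k).
\end{equation}
Thus $\PP(C_\U^\circ)$ consists of the sequences of rays $[x_k]$ with $\sup_k\delta_{C_k}(x_k,u_k)<\infty$, where two sequences are identified if their distance tends to zero along $\U$.

\begin{lemma}\label{lem:sat}
Every such ultraproduct is saturated.
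\end{lemma}
\begin{proof}
Choose representatives $x_n=(x_{n,k})_k$ with $x_{n,k}\in C_k$, and $w_i=(w_{i,k})_k$ as above. Let $A_n$ be the set of $k\geq n$ such that
\[
x_{n,k}\leq x_{m,k}+u_k/n\quad(m\leq n),\qquad |M(x_{n,k}/w_{i,k})-M(x_n/w_i)|\leq 1/n\quad(i=1,2).
\]
Then $A_n\in\U$. Let $n(k)$ be the largest $n$ with $k\in A_n$ and put $c_k:=x_{n(k),k}$. If there is no such $n$, put $c_k:=0$. As $0\leq c_k\leq x_{1,k}+u_k$ and $n(k)\to\infty$ along $\U$, the class $c$ of $(c_k)_k$ has the required properties.
\end{proof}

\section{Funk and reverse-Funk functions}\label{sec:funk}
We use a multiplicative, order-theoretic description of the Busemann points of the Funk metric $\log M(x/y)$ and of the reverse-Funk metric $\log M(y/x)$. Equivalent descriptions can be found in \cite{Wa3}.

\begin{definition}
A \emph{Funk function} is an order-preserving function $f\colon C^\circ\to(0,\infty)$, homogeneous of degree $1$, such that any two points of $\{f<1\}$ have an upper bound in $\{f<1\}$. A \emph{reverse-Funk function} is an order-reversing function $r\colon C^\circ\to(0,\infty)$, homogeneous of degree $-1$, such that any two points of $D_r:=\{r<1\}$ have a lower bound in $D_r$.
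\end{definition}

The monotonicity and homogeneity conditions amount to
\begin{equation}\label{eq:lip}
f(x)\leq M(x/y)f(y),\qquad r(x)\leq M(y/x)r(y)\qquad\text{for all }x,y\in C^\circ.
\end{equation}
In particular, $f$ and $r$ are continuous. Given (\ref{eq:lip}), the remaining condition says that for each finite $A\subseteq C^\circ$ and each $\theta>1$ there exists $z\in C^\circ$ with
\begin{equation}\label{eq:tight}
M(x/z)f(z)\leq\theta f(x),\quad\text{respectively}\quad M(z/x)r(z)\leq\theta r(x),\qquad\text{for all }x\in A.
\end{equation}
Indeed, one can take for $z$ an upper bound in $\{f<1\}$ of the points $x/(\theta f(x))$, respectively a lower bound in $D_r$ of the points $\theta r(x)x$. The converse follows by rescaling $z$. Applying (\ref{eq:tight}) with $A=\{x,y\}$ and letting $\theta\to1$ gives
\begin{equation}\label{eq:add}
f(x+y)\leq f(x)+f(y),\qquad \frac1{r(x+y)}\geq\frac1{r(x)}+\frac1{r(y)}.
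\end{equation}

We extend $f$ to $V$ by $f(v):=\inf\{f(x)\colon x\in C^\circ,\ x\geq v\}$. The extension is nonnegative, order-preserving and sublinear. Hence
\[
E_f:=\{c\in C\colon f(c)=0\}
\]
is a convex cone in $\partial C$ that contains every positive vector dominated by one of its points. Moreover, $f(x+c)=f(x)$ for $x\in C^\circ$ and $c\in E_f$.

Each $c\in C\setminus\{0\}$ defines a reverse-Funk function $r_c(x):=M(c/x)$, for which $D_{r_c}=c+C^\circ$. It satisfies
\begin{equation}\label{eq:rc}
1/r_c(x+tc)=1/r_c(x)+t\qquad\text{for }t\geq0.
\end{equation}

\begin{lemma}\label{lem:min}
The following assertions hold.
\begin{enumerate}[(1)]
\item Every pure functional is a Funk function.
\item Every Funk function is the maximum of the pure functionals that it dominates.
\item A Funk function dominated by a pure functional $\phi$ is a multiple of $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
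Let $\phi$ be pure. The function $p(v):=\inf\{\phi(z)\colon z\geq0,\ z\geq v\}$ is sublinear. A linear functional $\chi\leq p$ satisfies $0\leq\chi\leq\phi$ on $C$, so $\chi=t\phi$ with $0\leq t\leq1$. By the Hahn-Banach theorem, $p(v)\leq\max\{\phi(v),0\}$. If $x,y\in\{\phi<1\}$, we can thus find $z\geq0$ with $z\geq x-y$ and $\phi(y+z)<1$. As $y+z$ dominates $x$ and $y$, this proves (1).

Let $f$ be a Funk function, and put $\ell(\phi):=\sup\{\phi(z)\colon z\in C^\circ,\ f(z)<1\}$ for $\phi\in C^*$. Since $\{f<1\}$ is directed, $\ell\colon C^*\to[0,\infty]$ is additive. The set $B:=\{\ell\leq1\}$ consists of the linear functionals dominated by $f$, and is weak* compact and convex. So for each $x\in C^\circ$ there is an extreme point $\phi$ of $B$ with $\phi(x)=f(x)>0$. If $\phi=\phi_1+\phi_2$ with $\phi_i\in C^*\setminus\{0\}$, then $\phi$ is a proper convex combination of the points $\ell(\phi)\phi_i/\ell(\phi_i)$ of $B$. Hence each $\phi_i$ is a multiple of $\phi$, and $\phi$ is pure. This proves (2), and (3) follows from (2).
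\end{proof}

We recover the theorem of Noll and Sch\"affer \cite{NS,Sch}. It will be needed for spaces that may not be complete.

\begin{corollary}\label{cor:NS}
Every gauge-preserving bijection $T\colon C^\circ\to K^\circ$ extends to a linear isomorphism $V\to W$ mapping $C$ onto $K$.
\end{corollary}
\begin{proof}
By (\ref{eq:lip}) and (\ref{eq:tight}), composition with $T$ is a bijection between the Funk functions of the two cones. By Lemma \ref{lem:min}, the pure functionals are the Funk functions that dominate no Funk functions other than their own multiples. So $\psi\circ T$ is linear for each pure $\psi$ on $W$, and $T$ is additive and homogeneous. It therefore extends to a linear bijection from $V=C^\circ-C^\circ$ onto $W$, and the extension maps $C=\{v\colon v+C^\circ\subseteq C^\circ\}$ onto $K$.
\end{proof}

The next definition is a variant of Rieffel's notion of Busemann point \cite{Ri} that also includes the distance functions. It is clearly invariant under surjective isometries.

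\begin{definition}
A $1$-Lipschitz function $h$ on a metric space $(Z,\rho)$ is a \emph{Busemann function} if for each finite $A\subseteq Z$ and each $\epsilon>0$ there exists $z\in Z$ with
\begin{equation}\label{eq:bus}
\rho(x,z)+h(z)\leq h(x)+\epsilon\qquad\text{for all }x\in A.
\end{equation}
\end{definition}

\section{The isometries of Thompson's metric}\label{sec:T}
In this section we prove Theorem \ref{thm:T}, which is not used later. The following lemma is a form of a result in \cite{Wa3}.

\begin{lemma}\label{lem:T}
The logarithm of a Funk or reverse-Funk function is a Busemann function for $d_C$. Conversely, each Busemann function $h$ for $d_C$ satisfies $e^h=\max\{f,r\}$, where $f$ is a Funk function or zero, and $r$ is a reverse-Funk function or zero.
\end{lemma}
\begin{proof}
The first assertion follows from (\ref{eq:lip}) and (\ref{eq:tight}), on multiplying $z$ by a very small, respectively very large, scalar. For the second put
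\[
f(x):=\lim_{t\to\infty}e^{h(tx)}/t,\qquad r(x):=\lim_{t\to\infty}e^{h(x/t)}/t.
\]
Both quotients are nonincreasing in $t$, so $f,r\leq e^h$. For fixed $s$ and large $t$ we have $d_C(tx,sy)=\log(tM(x/y)/s)$, and hence $f(x)\leq M(x/y)e^{h(sy)}/s$. Thus $f$ satisfies (\ref{eq:lip}), and is either zero or everywhere positive.

Suppose that $f$ is positive. Given $A$ and $\theta$, choose $t$ with $e^{h(tx)}/t\leq\theta f(x)$ on $A$, and apply (\ref{eq:bus}) to $tA$ with $\epsilon=\log\theta$. This gives $M(x/z)f(z)\leq\theta^2f(x)$ on $A$, so $f$ is a Funk function. The argument for $r$ is the same.

Finally, $\max\{d_C(tx,z),d_C(x/t,z)\}=\log t+d_C(x,z)$ for $t\geq1$. Applying (\ref{eq:bus}) to $\{tx,x/t\}$ gives $\max\{h(tx),h(x/t)\}\geq\log t+h(x)$. So $\max\{f,r\}\geq e^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Let $\psi$ be a pure functional on $W$. By homogeneity, $\psi$ dominates no reverse-Funk function. So, by Lemmas \ref{lem:min} and \ref{lem:T}, $\log\psi$ is a Busemann function, and every Busemann function below it differs from it by a constant. The same is then true of $\log(\psi\circ\Phi)$. By Lemma \ref{lem:T}, $\psi\circ\Phi$ is a Funk function or a reverse-Funk function. We say that $\psi$ is of the first or second kind accordingly.

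For $y=\Phi(x)$ put $Qy:=(2\Phi(2x)-\Phi(x))/3$. Then $\psi(Qy)=\psi(y)$ if $\psi$ is of the first kind, and $\psi(Qy)=0$ otherwise. By Lemma \ref{lem:pure}, $Q$ extends to a linear projection such that $Q$ and $I-Q$ map $K$ into $K$. Put $K_1:=QK$ and $K_2:=(I-Q)K$, and write $\Phi(x)=y_1+y_2$ accordingly. Testing against pure functionals shows that $y_1$ is an order-preserving function of $x$, that $y_2$ is an order-reversing one, and that $\Phi(tx)=ty_1+t^{-1}y_2$.

The same reasoning for $\Phi^{-1}$ gives $C=C_1\oplus C_2$ and $\Phi^{-1}(ty)=tx_1+t^{-1}x_2$. The two identities combine to give
\[
\Phi(sx_1+tx_2)=sy_1+t^{-1}y_2\qquad\text{for all }s,t>0.
\]
Every point of $C_2^\circ$ lies between two positive multiples of $x_2$, so by monotonicity $y_1$ does not depend on $x_2$. Likewise, $y_2$ does not depend on $x_1$. We obtain bijections $\Phi_i\colon C_i^\circ\to K_i^\circ$. The map $\Phi_1$ and its inverse are order-preserving and homogeneous, so $\Phi_1$ is linear by Corollary \ref{cor:NS}. The map $\Phi_2$ and its inverse are order-reversing and homogeneous of degree $-1$, so $\Phi_2$ is gauge-reversing.
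\end{proof}

\section{The incidence graph of Hilbert's metric}\label{sec:graph}
We call a Funk function $f$ and a reverse-Funk function $r$ \emph{incident} if $\inf_{C^\circ}fr=0$, or equivalently $\inf_{D_r}f=0$. Note that $f$ and $r_c$ are incident if and only if $c\in E_f$.

The \emph{incidence graph} of $C$ is the bipartite graph whose edges are the incident pairs $(f,r)$, and whose vertices are the functions occurring in such pairs. Here functions that differ by a positive factor are identified. Two distinct edges are \emph{adjacent} if they share a vertex.

For example, the graph of a Lorentz cone is a union of disjoint edges. For $\R^n_+$ the edges are the pairs $(\max_i x_iz_i,\max_i y_i/x_i)$, where $y,z\in\R^n_+$ are nonzero and have disjoint supports; compare \cite[Section 5.1]{LLNW}. If $n\geq3$ this graph is connected, and inversion interchanges its two sides.

The main result of this section is the following.

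\begin{theorem}\label{thm:graph}
Let $V$ and $W$ be saturated, and let $\Phi\colon\PP(C^\circ)\to\PP(K^\circ)$ be a surjective isometry. There is a bijection $\Gamma\mapsto\Gamma'$ between the connected components of the two incidence graphs with the following property. For each $\Gamma$ there is a bijective lift $\Phi_\Gamma$ of $\Phi$ such that $v\mapsto v\circ\Phi_\Gamma^{-1}$ is a graph isomorphism of $\Gamma$ onto $\Gamma'$, and either
\begin{enumerate}[(a)]
\item $\Phi_\Gamma$ is homogeneous of degree $1$, and the isomorphism takes Funk functions to Funk functions and reverse-Funk functions to reverse-Funk functions, or
\item $\Gamma$ has more than one edge, $\Phi_\Gamma$ is homogeneous of degree $-1$, and the isomorphism interchanges the two kinds of function.
\end{enumerate}
\end{theorem}

We call $\Gamma$ \emph{preserved} in case (a) and \emph{reversed} in case (b). The first step is to describe the edges in metric terms. This is essentially Walsh's description of the Busemann points \cite{Wa1,Wa3}.

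\begin{proposition}\label{prop:edges}
The map $(f,r)\mapsto\log(fr)$ is a bijection from the set of edges onto the set of Busemann functions for $\delta_C$ that are unbounded below, taken modulo additive constants.
\end{proposition}
\begin{proof}
Let $(f,r)$ be an edge. The function $h:=\log(fr)$ is unbounded below, and it is $1$-Lipschitz by (\ref{eq:lip}). Given a finite set $A$ and $\theta>1$, choose successively
\begin{itemize}
\item $w\in C^\circ$ with $f(w)=1$ and $M(x/w)\leq\theta f(x)$ on $A$,
\item $\epsilon>0$ with $\epsilon M(w/x)\leq(\theta-1)r(x)$ on $A$,
\item $g\in D_r$ with $g\leq\theta r(x)x$ on $A$ and $f(g)\leq(\theta-1)\epsilon$.
\end{itemize}
The last choice is possible because $D_r$ is directed and $\inf_{D_r}f=0$. The point $z:=g+\epsilon w$ satisfies $f(z)\leq\theta\epsilon$ and $r(z)\leq1$. For $x\in A$ we also have $M(x/z)\leq\theta f(x)/\epsilon$ and $M(z/x)\leq(2\theta-1)r(x)$. So
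\[
\delta_C(x,z)+h(z)\leq h(x)+\log(\theta^2(2\theta-1)),
\]
and $h$ is a Busemann function.

Conversely, let $h$ be a Busemann function that is unbounded below. For each pair $\alpha=(A,\epsilon)$ choose $z_\alpha$ as in (\ref{eq:bus}), scaled so that $M(u/z_\alpha)=1$. Along the resulting net, the product of the functions $M(\cdot/z_\alpha)$ and $e^{h(z_\alpha)}M(z_\alpha/\cdot)$ converges pointwise to $e^h$. Since $1/M(u/x)\leq M(x/z_\alpha)\leq M(x/u)$, both factors converge pointwise along a subnet. The limits $f$ and $r$ are positive, satisfy (\ref{eq:lip}), and have product $e^h$.

Now let $f$ and $r$ be any positive functions satisfying (\ref{eq:lip}) with $fr=e^h$. For $\alpha=(A,\epsilon)$ and $x\in A$, inequality (\ref{eq:bus}) reads
\[
\frac{M(x/z_\alpha)f(z_\alpha)}{f(x)}\cdot\frac{M(z_\alpha/x)r(z_\alpha)}{r(x)}\leq e^\epsilon .
\]
Both factors are at least $1$, so both lie in $[1,e^\epsilon]$. Thus (\ref{eq:tight}) holds, and $(f,r)$ is an edge. Moreover, $f(x)/f(u)=\lim_\alpha M(x/z_\alpha)$, so the edge is determined by $h$.
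\end{proof}

The next proposition detects adjacency, and is the heart of the argument.

\begin{proposition}\label{prop:key}
Let $(f_1,r_1)$ and $(f_2,r_2)$ be edges, and put $k:=\log(f_1r_1)-\log(f_2r_2)$.
\begin{enumerate}[(i)]
\item If the edges share a vertex, then $k$ is $1$-Lipschitz for $\delta_C$.
\item If $k$ is $1$-Lipschitz and one of the functions $\log(f_1/f_2)$ and $\log(r_1/r_2)$ is unbounded, then the other one is constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Assertion (i) follows from (\ref{eq:lip}). For (ii) suppose that $k$ is $1$-Lipschitz.

We first show that $f_1$ and $r_2$ are incident. Suppose that $\gamma:=\inf f_1r_2>0$, and fix $\lambda>\max\{r_1(u),r_2(u)\}$. For $\sigma\geq1$ choose $g_i\in D_{r_i}$ with $g_i\leq\lambda u$ and $f_i(g_i)\leq1/\sigma$. Put $x:=u+\sigma g_1$ and $\tilde x:=x+\sigma g_2$. Then
\begin{align*}
f_1(x)&\leq f_1(u)+1, & f_1(\tilde x)&\geq\sigma f_1(g_2)\geq\gamma\sigma,\\
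r_1(x)&\leq1/\sigma, & r_1(\tilde x)&\geq r_1(u)/(1+2\lambda\sigma),\\
f_2(x)&\geq f_2(u), & f_2(\tilde x)&\leq f_2(x)+1,\\
r_2(x)&\geq\gamma/f_1(x), & r_2(\tilde x)&\leq1/\sigma.
\end{align*}
Hence $k(\tilde x)-k(x)\geq2\log\sigma-O(1)$ as $\sigma\to\infty$. But $x\leq\tilde x\leq(1+\lambda\sigma)x$, so $\delta_C(x,\tilde x)\leq\log\sigma+O(1)$, which is a contradiction. By symmetry, $f_i$ and $r_j$ are incident for all $i$ and $j$.

Put $\alpha:=\inf r_2/r_1$ and $\beta:=\inf r_1/r_2$. Then $\alpha\beta\leq1$, with equality exactly when $r_1/r_2$ is constant, and $\alpha\beta=0$ exactly when $\log(r_1/r_2)$ is unbounded. For $t>0$ we claim that
\begin{equation}\label{eq:sup}
\sup r_1(g_1+tg_2)=\frac1{1+\alpha t},\qquad \sup r_2(g_1+tg_2)=\frac1{\beta+t},
\end{equation}
where the suprema are over $g_1\in D_{r_1}$ and $g_2\in D_{r_2}$. The upper bounds follow from (\ref{eq:add}). For the lower bounds take $g_i=\theta r_i(y)y$, let $\theta$ decrease to $1$, and vary $y\in C^\circ$.

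Now let $\tau>1$, and let $w,\tilde w\in C^\circ$ satisfy $w\leq\tilde w\leq\tau w$. The points
\[
x:=g_1+tg_2+\epsilon w\qquad\text{and}\qquad\tilde x:=g_1+\tau tg_2+\epsilon\tilde w
\]
satisfy $x\leq\tilde x\leq\tau x$, so $k(\tilde x)-k(x)\leq\log\tau$. Let $g_1$ and $g_2$ decrease along the directed sets $D_{r_1}$ and $D_{r_2}$. As $f_i(g_j)\to0$, we have $f_i(x)\to\epsilon f_i(w)$ and $f_i(\tilde x)\to\epsilon f_i(\tilde w)$. Then let $\epsilon\to0$. The values $r_i(x)$ and $r_i(\tilde x)$ increase under both operations, so their iterated limits are the suprema in (\ref{eq:sup}), for $t$ and $\tau t$ respectively. Writing $p:=f_1/f_2$ and $q(t):=(\beta+t)/(1+\alpha t)$, we obtain
\begin{equation}\label{eq:pq}
\frac{p(\tilde w)}{p(w)}\cdot\frac{q(\tau t)}{q(t)}\leq\tau\qquad\text{whenever }t>0\text{ and }w\leq\tilde w\leq\tau w.
\end{equation}

Suppose that $\log(r_1/r_2)$ is unbounded. Then $q(\tau t)/q(t)$ tends to $\tau$, as $t\to0$ if $\beta=0$, and as $t\to\infty$ if $\alpha=0$. So (\ref{eq:pq}) gives $p(\tilde w)\leq p(w)$ whenever $w\leq\tilde w$. Since $p$ is scale-invariant, it is constant.

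Suppose that $\log p$ is unbounded. After interchanging the two edges if necessary, $p$ is unbounded above. For $\eta>0$ we can then choose $c\in C^\circ$ with $f_1(c)=1/\eta$ and $f_2(c)\leq\eta$. The points $w:=u+c$ and $\tilde w:=u+\tau c$ satisfy
\[
\frac{p(\tilde w)}{p(w)}\geq\frac{\tau}{1+\eta f_1(u)}\cdot\frac{f_2(u)}{f_2(u)+\tau\eta}.
\]
Letting $\eta\to0$ in (\ref{eq:pq}) shows that $q$ is nonincreasing. Hence $\alpha\beta=1$, and $r_1/r_2$ is constant.
\end{proof}

To handle edges whose Busemann functions have bounded difference, we use saturation.

\begin{lemma}\label{lem:nb}
Let $V$ be saturated.
\begin{enumerate}[(1)]
\item If $r$ is incident to $f_1$ and $f_2$, and $w_1,w_2\in C^\circ$, then there exists a nonzero $c\in E_{f_1}\cap E_{f_2}$ with $r_c(w_i)=r(w_i)$ for $i=1,2$.
\item If a Funk vertex $f$ has degree at least two, then $E_f$ contains points $d_1$ and $d_2$, neither of which is dominated by a multiple of the other.
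\item If a vertex has degree at least two and $v$ is one of its neighbours, then it has a neighbour $\tilde v$ such that $\log(\tilde v/v)$ is unbounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a decreasing sequence $g_n\in D_r$ with $f_i(g_n)\leq1/n$ and $g_n\leq(1+1/n)r(w_i)w_i$ for $i=1,2$. By (\ref{eq:lip}), $M(g_n/w_i)\geq r(w_i)$, so $M(g_n/w_i)\to r(w_i)$. The lower bound $c$ given by saturation proves (1).

For (2), take two neighbours of $f$ and two points $w_1,w_2$ at which their ratio has different values. By (1) there are linearly independent $c_1,c_2\in E_f$. Let $d_1$ and $d_2$ span the extreme rays of the two-dimensional cone $C\cap\mathrm{span}\{c_1,c_2\}$. Both are dominated by multiples of $c_1+c_2$, so they lie in $E_f$, and they have the required property.

For (3), consider first a Funk vertex $f$, and take $d_1,d_2$ from (2). An inequality $r_{d_1}\leq\lambda r_{d_2}$, evaluated at $d_2+\epsilon u$ with $\epsilon\to0$, would give $d_1\leq\lambda d_2$. So $r_{d_1}/r_{d_2}$ is unbounded, and one of $r_{d_1},r_{d_2}$ can serve as $\tilde v$. Next consider a reverse-Funk vertex $r$. If $v$ is pure, any other neighbour will do by Lemma \ref{lem:min}(3). Otherwise take a pure functional $\tilde v\leq v$. It is incident to $r$, and $v/\tilde v$ is unbounded by Lemma \ref{lem:min}(3).
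\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Write $h_e$ for the Busemann function of an edge $e$. By Proposition \ref{prop:edges} there is a bijection $e\mapsto e'$ between the edges of the two graphs such that $h_{e'}=h_e\circ\Phi^{-1}$, up to constants. We claim that it preserves adjacency.

Let $e_1$ and $e_2$ be adjacent. By Proposition \ref{prop:key}(i), $h_{e_1'}-h_{e_2'}$ is $1$-Lipschitz. If this difference is unbounded, then $e_1'$ and $e_2'$ are adjacent by Proposition \ref{prop:key}(ii). If it is bounded, Lemma \ref{lem:nb}(3) gives an edge $e_3$ through the common vertex of $e_1$ and $e_2$ such that $h_{e_3}-h_{e_1}$ and $h_{e_3}-h_{e_2}$ are unbounded. By the case just treated, $e_3'=(f,r)$ is adjacent to $e_1'$ and $e_2'$.

If $e_1'$ and $e_2'$ were not adjacent, we would have, up to relabelling, $e_1'=(f,r_1)$ and $e_2'=(f_2,r)$. Both $\log(f/f_2)$ and $\log(r_1/r)$ would be unbounded, contradicting Proposition \ref{prop:key}(ii). This proves the claim. The same applies to $\Phi^{-1}$, so the components of the two graphs correspond.

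We now argue as in Whitney's theorem on line graphs \cite{Wh}. A bipartite graph has no triangles. So the maximal sets of pairwise adjacent edges with more than one member are exactly the sets of edges through the vertices of degree at least two. Hence there is a bijection $v\mapsto v'$ between such vertices, with $v\in e$ if and only if $v'\in e'$.

In a component $\Gamma$ with more than one edge, each remaining vertex lies on a single edge, whose other end has degree at least two. The bijection therefore extends to a graph isomorphism $\Gamma\to\Gamma'$ inducing $e\mapsto e'$. Being an isomorphism of connected bipartite graphs, it either preserves or interchanges the two sides. If $\Gamma$ is a single edge, we choose the isomorphism that preserves them.

Fix a Funk function $f$ in $\Gamma$ and a function $f'$ representing the corresponding vertex of $\Gamma'$. Let $\Phi_\Gamma(x)$ be the point of the ray $\Phi[x]$ with $f'(\Phi_\Gamma(x))=f(x)$. This lift is homogeneous of degree $1$ if $f'$ is a Funk function, and of degree $-1$ otherwise. In both cases it is bijective. If $v$ and $w$ span an edge of $\Gamma$, then $(v'w')\circ\Phi_\Gamma$ is proportional to $vw$. So $v'\circ\Phi_\Gamma$ is proportional to $v$ if and only if $w'\circ\Phi_\Gamma$ is proportional to $w$. By connectedness this holds for all vertices of $\Gamma$.
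\end{proof}

\section{The isometries of Hilbert's metric}\label{sec:H}
In this section we prove Theorem \ref{thm:H} and its consequences. Up to the end of Proposition \ref{prop:pres}, the spaces $V$ and $W$ are saturated, and $\Phi$ and its lifts $\Phi_\Gamma$ are as in Theorem \ref{thm:graph}. The lifts $\Phi_\Gamma^{-1}$ play the same role for $\Phi^{-1}$.

\begin{lemma}\label{lem:mono}
Let $z\in C^\circ$, and let $c\in\partial C\setminus\{0\}$ be such that $r_c$ lies in $\Gamma$. Put $y:=\Phi_\Gamma(z)$ and $\tilde y:=\Phi_\Gamma(z+c)$. If $\Gamma$ is preserved, then $M(y/\tilde y)=1$, so $y\leq\tilde y$. If $\Gamma$ is reversed, then $M(\tilde y/y)=1$, so $\tilde y\leq y$.
\end{lemma}
\begin{proof}
Take a pure functional $\phi$ with $\phi(c)=0$. It is a neighbour of $r_c$, so it lies in $\Gamma$. We have $M(z/z+c)=1$ and $M(z+c/z)=\lambda$, where $\lambda:=1+r_c(z)$. As $\Phi$ is an isometry,
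\[
M(y/\tilde y)M(\tilde y/y)=\lambda .
\]
Also $\phi(z)=\phi(z+c)$, and $r_c(z)=\lambda r_c(z+c)$ by (\ref{eq:rc}). Apply (\ref{eq:lip}) to $\phi\circ\Phi_\Gamma^{-1}$ and $r_c\circ\Phi_\Gamma^{-1}$. If $\Gamma$ is preserved, we get $M(y/\tilde y)\geq1$ and $M(\tilde y/y)\geq\lambda$. If it is reversed, we get $M(\tilde y/y)\geq1$ and $M(y/\tilde y)\geq\lambda$. In each case both inequalities must be equalities.
\end{proof}

\begin{proposition}\label{prop:rev}
If a component $\Gamma$ is reversed, then $\Phi_\Gamma$ is gauge-reversing.
\end{proposition}
\begin{proof}
The component has a vertex of degree at least two. Replacing $\Phi$ by $\Phi^{-1}$ if necessary, we may assume that it is a reverse-Funk vertex. By Lemma \ref{lem:nb}(1) there is $a\in\partial C\setminus\{0\}$ such that $r_a$ lies in $\Gamma$ and has degree at least two. So $f:=r_a\circ\Phi_\Gamma^{-1}$ is a Funk vertex of $\Gamma'$ of degree at least two. Take $d_1,d_2\in E_f\subseteq K$ as in Lemma \ref{lem:nb}(2).

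We claim that $r_b$ lies in $\Gamma'$ for every $b\in\partial K\setminus\{0\}$. If $d_1+b\in\partial K$, some pure functional vanishes on both $d_1$ and $b$, and the claim follows. So suppose that $y:=d_1+b\in K^\circ$. Put
\[
x:=\Phi_\Gamma^{-1}(y)\qquad\text{and}\qquad y_n:=\Phi_\Gamma(x+na)\quad\text{for }n\geq0.
\]
The sequence $(y_n)_n$ is decreasing by Lemma \ref{lem:mono}, and $f(y_n)=r_a(x+na)\to0$.

For $i=1,2$ the function $r_{d_i}\circ\Phi_\Gamma$ is a Funk function incident to $r_a$, so it is unchanged when $a$ is added to its argument. Thus $M(d_i/y_n)=M(d_i/y)$ for all $n$, which gives
\[
d_1\leq y_n\qquad\text{and}\qquad d_2\leq M(d_2/y)\,y_n.
\]
The vectors $z_n:=y_n-d_1$ therefore form a decreasing sequence with $0\leq z_n\leq b$. They do not converge to $0$, since otherwise $d_2\leq M(d_2/y)d_1$. By saturation they have a nonzero lower bound $c\in K$. As $f(c)\leq f(y_n)\to0$, the vertex $r_c$ lies in $\Gamma'$. As $c\leq b$, a pure functional vanishing on $b$ is a common neighbour of $r_b$ and $r_c$. This proves the claim.

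Now let $x_1,x_2\in C^\circ$ be linearly independent, and put $w_i:=\Phi_\Gamma(x_i)$. The point $M(w_1/w_2)w_2-w_1$ lies in $\partial K\setminus\{0\}$. A pure functional $\psi$ vanishing on it lies in $\Gamma'$ by the claim, so $\psi\circ\Phi_\Gamma$ is a reverse-Funk function. By (\ref{eq:lip}),
\[
M(w_1/w_2)=\psi(w_1)/\psi(w_2)\leq M(x_2/x_1).
\]
Likewise $M(w_2/w_1)\leq M(x_1/x_2)$. Since $\Phi$ is an isometry, both are equalities. For proportional $x_1$ and $x_2$ the equalities follow from homogeneity.
\end{proof}

\begin{proposition}\label{prop:pres}
If every component is preserved, then $\Phi$ has a linear lift.
\end{proposition}
\begin{proof}
We may assume that $\dim V\geq2$. A two-dimensional subspace that meets $C^\circ$ meets it in a set $\{sa+tb\colon s,t>0\}$ with $a,b\in\partial C$. The first three steps show that $\Phi$ has a linear lift on this set.

\medskip\noindent\emph{Step 1: two faces.}
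Choose pure functionals $\phi$ and $\psi$ with $\phi(a)=0$ and $\psi(b)=0$. Let $\Phi_1$ and $\Phi_2$ be the lifts belonging to the components of $\phi$ and $\psi$, and put $\phi':=\phi\circ\Phi_1^{-1}$ and $\psi':=\psi\circ\Phi_2^{-1}$.

These Funk functions are pure. Indeed, a pure functional $\chi\leq\phi'$ is incident to every neighbour of $\phi'$, so it lies in the same component. Hence $\chi\circ\Phi_1$ is a Funk function dominated by $\phi$, and is a multiple of $\phi$. So $\phi'$ is a multiple of $\chi$, and the same argument applies to $\psi'$.

Let $E,F\subseteq C$ and $E',F'\subseteq K$ be the faces on which $\phi,\psi$ and $\phi',\psi'$ vanish, respectively. By Lemma \ref{lem:mono}, for $z\in C^\circ$,
\begin{equation}\label{eq:faces}
\Phi_1(z+c)-\Phi_1(z)\in E'\quad(c\in E),\qquad \Phi_2(z+c)-\Phi_2(z)\in F'\quad(c\in F).
\end{equation}
Put $J:=E+F$ and $J':=E'+F'$.

\medskip\noindent\emph{Step 2: the two lifts are proportional on $J\cap C^\circ$.}
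Write $\Phi_2=\mu\Phi_1$. Then $\mu(z)=(\psi/\phi)(z)\cdot(\phi'/\psi')(\Phi[z])$, so $\mu$ is continuous and scale-invariant. Let $z=p+q\in C^\circ$ with $p\in E$ and $q\in F$. Note that $p$ and $q$ are nonzero.

We first show that
\begin{equation}\label{eq:line}
\mu(p+tq)=\mu(z)\qquad\text{for }t>1.
\end{equation}
Put $\tilde z:=p+tq$, so that $\delta_C(z,\tilde z)=\log t$. As $tz-\tilde z\in E$, Lemma \ref{lem:mono} gives $M(\Phi_1(\tilde z)/\Phi_1(z))=t$, and therefore $M(\Phi_1(z)/\Phi_1(\tilde z))=1$. As $\tilde z-z\in F$, it also gives $M(\Phi_2(z)/\Phi_2(\tilde z))=1$. Comparing the last two equalities proves (\ref{eq:line}).

Next let $c\in F$. We have $r_p(z)=r_p(z+c)=1$, because $p\leq z\leq z+c$ and $\psi$ takes the same value at these three points. The function $r_p\circ\Phi_1^{-1}$ is a reverse-Funk function, and its values at $\Phi_2(z)$ and $\Phi_2(z+c)$ are $1/\mu(z)$ and $1/\mu(z+c)$. As $\Phi_2(z)\leq\Phi_2(z+c)$, we get $\mu(z)\leq\mu(z+c)$.

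This inequality and (\ref{eq:line}) hold at every point of $J\cap C^\circ$. So for $0<s<t$,
\[
\mu(z+sc)\leq\mu(z+tc)\leq\mu\big(p+(t/s)(q+sc)\big)=\mu(z+sc).
\]
Thus $\mu(z+sc)$ is independent of $s>0$, and by continuity $\mu(z+c)=\mu(z)$. Interchanging the roles of the two faces gives the same identity for $c\in E$. Hence $\mu(z_1)=\mu(z_1+z_2)=\mu(z_2)$ for all $z_1,z_2\in J\cap C^\circ$. After rescaling $\Phi_2$ we may assume that $\Phi_1=\Phi_2$ on $J\cap C^\circ$.

\medskip\noindent\emph{Step 3: linearity on a subcone.}
By (\ref{eq:faces}) and Step 2, $\Phi_1(z+c)-\Phi_1(z)\in J'$ whenever $z\in J\cap C^\circ$ and $c\in J$. Taking $c=z$ shows that $\Phi_1(z)\in J'$. The same arguments apply to $\Phi^{-1}$, with $\phi'$ and $\psi'$ in place of $\phi$ and $\psi$. So $\Phi_1$ is a homogeneous bijection of $J\cap C^\circ$ onto $J'\cap K^\circ$, and
\begin{equation}\label{eq:order}
\tilde z-z\in J\quad\Longleftrightarrow\quad\Phi_1(\tilde z)-\Phi_1(z)\in J'\qquad(z,\tilde z\in J\cap C^\circ).
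\end{equation}

Put $x:=a+b$, and let $Y$ be the space of all $v$ such that $\lambda x\pm v\in J$ for some $\lambda>0$. The cone
\[
C_Y:=\{v\in Y\colon v+\epsilon x\in J\text{ for all }\epsilon>0\}
\]
is contained in $C$, and makes $Y$ an order unit space with order unit $x$. Its interior consists of the points $z$ such that $z-\epsilon x\in J$ and $x-\epsilon z\in J$ for some $\epsilon>0$. On this interior, the $M$-function of $C_Y$ is $\inf\{\lambda\colon\lambda\tilde z-z\in J\}$.

Define $K_Y$ in the same way from $J'$ and $\Phi_1(x)$. By (\ref{eq:order}), $\Phi_1$ is a gauge-preserving bijection of $C_Y^\circ$ onto $K_Y^\circ$. It is therefore linear on $C_Y^\circ$ by Corollary \ref{cor:NS}, and $C_Y^\circ$ contains $sa+tb$ for all $s,t>0$.

\medskip\noindent\emph{Step 4: gluing.}
We have shown that $\Phi$, and likewise $\Phi^{-1}$, has a linear lift on each two-dimensional section. Such a lift is injective, and hence unique up to a scalar. Choose $u'$ on the ray $\Phi[u]$. Let $T$ be the lift of $\Phi$ with $Tu=u'$ that is linear on every two-dimensional section through $u$. It remains to show that $T(x_1+x_2)=Tx_1+Tx_2$ for $x_1,x_2\in C^\circ$.

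This is clear if $u,x_1,x_2$ are linearly dependent. Otherwise $u'$, $y_1:=Tx_1$ and $y_2:=Tx_2$ are linearly independent, since $\Phi^{-1}$ maps two-dimensional sections into two-dimensional sections. For $s>0$ the point $su+x_1+x_2$ lies in the span of $su+x_1$ and $x_2$, and in the span of $su+x_2$ and $x_1$. Its image $su'+T(x_1+x_2)$ therefore lies in
\[
\mathrm{span}\{su'+y_1,y_2\}\cap\mathrm{span}\{su'+y_2,y_1\}=\R(su'+y_1+y_2).
\]
As this holds for all $s>0$, we get $T(x_1+x_2)=y_1+y_2$. So $T$ is an additive homogeneous bijection of $C^\circ$ onto $K^\circ$, and it extends to a linear isomorphism mapping $C$ onto $K$.
\end{proof}

We can now remove the saturation hypothesis.

\begin{proof}[Proof of Theorem \ref{thm:H}]
Take $u'$ on the ray $\Phi[u]$, and form the ultraproducts $V_\U$ and $W_\U$ of the constant sequences $(V,C,u)$ and $(W,K,u')$. They are saturated by Lemma \ref{lem:sat}. They contain $V$ and $W$ as the constant sequences, with the same $M$-functions by (\ref{eq:ultra}).

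Applying $\Phi$ termwise gives a surjective isometry $\PP(C_\U^\circ)\to\PP(K_\U^\circ)$ that extends $\Phi$. By Propositions \ref{prop:rev} and \ref{prop:pres} it has a lift $T$ that is gauge-reversing or linear. For $x\in C^\circ$ the point $Tx$ lies on the ray $\Phi[x]\subseteq K^\circ$. As $T$ is homogeneous of degree $\pm1$, it maps $C^\circ$ bijectively onto $K^\circ$. This restriction is the required lift.
\end{proof}

For Corollary \ref{cor:JB} we use the following result.

\begin{theorem}[Roelands and Tiersma \cite{RT}]\label{thm:RT}
Let $(V,C,u)$ and $(W,K,u')$ be complete order unit spaces. If there is a gauge-reversing bijection $C^\circ\to K^\circ$, then $C$ and $K$ are linearly isomorphic, and $V$ is a JB-algebra with unit $u$ and cone of squares $C$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:JB}]
Assertion (i) follows from Theorems \ref{thm:H} and \ref{thm:RT}. The composition of two gauge-reversing bijections is linear by Corollary \ref{cor:NS}. So the collineations have index at most two in the isometry group, and index two is possible only if $V$ is a JB-algebra. In a unital JB-algebra inversion is order-reversing on $C^\circ$, see \cite{HS}, and hence gauge-reversing. It remains to decide when it induces a collineation.

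If it does, then $u$, $x^{-1}$ and $(u+x)^{-1}$ are linearly dependent for each $x\in C^\circ$. By the functional calculus, $x$ then has at most two spectral values. Conversely, if all spectra have at most two points, then $x^2\in\mathrm{span}\{u,x\}$ for all $x$. Such a quadratic algebra splits as $\R u\oplus H$, where $v^2\in\R u$ for all $v\in H$. On $C^\circ$ the inverse of $\lambda u+v$ is then a positive multiple of $\lambda u-v$, so inversion induces a collineation.
\end{proof}

Finally, Theorem \ref{thm:H} implies that an almost isometry nearly preserves or nearly reverses the Funk metric. The estimate depends neither on the domains nor on their dimension.

\begin{corollary}\label{cor:stable}
For all $R,\epsilon>0$ there exists $\eta>0$ with the following property. Let $(V,C,u)$ and $W$ be any order unit spaces, and let $\Phi\colon\PP(C^\circ)\to\PP(K^\circ)$ be a surjection that changes all distances by at most $\eta$. Then $\Phi$ has a lift $T$ such that one of the inequalities
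\[
\left|\log\frac{M(Tx/Ty)}{M(x/y)}\right|\leq\epsilon,\qquad\left|\log\frac{M(Tx/Ty)}{M(y/x)}\right|\leq\epsilon
\]
holds for all $x,y\in C^\circ$ within Hilbert distance $R$ of $u$.
\end{corollary}
\begin{proof}
Take $u'$ on the ray $\Phi[u]$. Define lifts $T_+$ and $T_-$ by $M(T_+x/u')=M(x/u)$ and $M(T_-x/u')=M(u/x)$. Suppose that for each $k$ there is a surjection $\Phi_k$, with $\eta=1/k$, such that $T_+$ violates the first inequality and $T_-$ violates the second. By homogeneity, the points at which this happens may be taken of norm one.

The maps $\Phi_k$ induce a surjective isometry between the Hilbert's metric spaces of the ultraproducts. By Theorem \ref{thm:H} it has a gauge-preserving or gauge-reversing lift, which we scale so that it takes order unit to order unit. By (\ref{eq:ultra}), this lift is given termwise by the maps $T_+$ or by the maps $T_-$. Evaluating it on the sequences of points chosen above gives a contradiction.
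\end{proof}

\end{document}
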